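\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\ep{\varepsilon}
\def\T{\mathcal T}

\begin{document}
\title[A singular minimizer in dimension four]{A singular minimizer in dimension four\\ for rotation invariant Bernoulli problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study singular free boundaries of minimizers of
$J(v)=\int\big(G(|\nabla v|)+\lambda\chi_{\{v>0\}}\big)\,dx$.
When $G(t)=t^2$, singularities first occur in dimension seven.

We prove that for other rotation invariant energies they occur in dimension
four. For every $1<p<\infty$ we construct an integrand $G$, smooth with $G''>0$
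in $(0,\infty)$ and with $p$-growth at zero and at infinity, that has a nonflat
minimizing cone in $\R^4$. For $p=2$ it is smooth and uniformly convex, and
belongs to the class of Alt, Caffarelli and Friedman.

We also prove that four is the least dimension for cones with the same symmetry:
in $\R^3$ no such cone is a minimizer, whatever the integrand $G$. This covers
the $p$-Laplacian for all $p$. The obstruction is not infinitesimal, since for
suitable $G$ the three dimensional cone is stable.
\end{abstract}
\maketitle

\section{Introduction}

We are concerned with the dimension in which singularities appear on the free
boundaries of nonnegative minimizers of
\begin{equation}\label{J}
J_\Omega(v)=\int_\Omega\Big(G(|\nabla v|)+\lambda\chi_{\{v>0\}}\Big)\,dx,
\qquad \Omega\subset\R^N,
\end{equation}
where $G$ is convex and $\lambda>0$. With $g=G'$, the associated free boundary
problem is
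\begin{equation}\label{P}\tag{$P(G,\lambda)$}
\begin{cases}
\operatorname{div}\Big(g(|\nabla u|)\dfrac{\nabla u}{|\nabla u|}\Big)=0
&\text{in }\{u>0\},\\[2mm]
u=0,\quad |\nabla u|\,g(|\nabla u|)-G(|\nabla u|)=\lambda
&\text{on }\partial\{u>0\}.
\end{cases}
\end{equation}

For $G(t)=t^2$, Alt and Caffarelli \cite{AC} showed that the free boundary is
smooth outside a set of $\mathcal H^{N-1}$-measure zero. The same was proved for
uniformly elliptic $G$ by Alt, Caffarelli and Friedman \cite{ACF}, for
$G(t)=t^p$ by Danielli and Petrosyan \cite{DP}, and for Orlicz growth by
Mart\'\i nez and Wolanski \cite{MW}. Lederman and Wolanski \cite{LW} obtained it
for the inhomogeneous $p(x)$-Laplacian, whose blow ups lead again to \eqref{J}.
These theorems leave open how large the exceptional set is, and in which
dimensions it is empty.

The answer is known for $G(t)=t^2$. The monotonicity formula of Weiss \cite{W}
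reduces the question to cones. Minimizing cones are flat for $N\le6$ by
\cite{CJK,JS} and the recent preprint \cite{O}, and there is a singular one for
$N=7$ \cite{DJ}. Regularity in low dimensions persists for $G(t)=t^p$ with $p$
close to $2$ \cite{Pe}, and minimizing cones in $\R^3$ are flat when the
ellipticity ratio of $G$ is close to one \cite{K}.

Far from the Laplacian, the best result is due to De Rosa, Neumayer and Yu
\cite{DNY}. They prove that the singular set has codimension larger than two, for
the $p$-Laplacian and for uniformly convex integrands $\Phi(\nabla v)$ with no
symmetry. They also announce a singular minimizer in $\R^3$ in the latter class.
This parallels the theory of minimal hypersurfaces, where anisotropy lowers the
first singular dimension from eight to four \cite{Mo}. There, rotation invariance
restores the classical dimension, and one could expect the same for \eqref{J}.
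The singular minimizers of rotation invariant energies that we know from the
literature, including the capillary cones of \cite{FTW}, all have $N\ge7$.

Our main result shows that this expectation is false. \emph{For every
$1<p<\infty$ there is an elliptic integrand $G$ with $p$-growth for which
\eqref{J} has a one-homogeneous global minimizer in $\R^4$ whose free boundary is
a double circular cone} (Theorem \ref{main}). The integrand satisfies the
assumptions of \cite{MW}, and for $p=2$ those of \cite{ACF}. Thus the singular
set in these classes can have dimension $N-4$ (Corollary \ref{cyl}).

We then show that the dimension cannot be lowered within this family.
\emph{In $\R^3$ no symmetric double circular cone is a minimizer, for any $G$}
(Theorem \ref{three}). For the Laplacian this goes back to \cite{AC}. Here no
restriction is placed on the ellipticity ratio, so the result applies to the
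$p$-Laplacian for all $1<p<\infty$. It cannot be obtained from the second
variation: \emph{for suitable $G$, the double cone in $\R^3$ minimizes among all
competitors $w\ge u-c|x|$} (Theorem \ref{stable}). In particular, the theorem of
Caffarelli, Jerison and Kenig \cite{CJK} that stable cones in $\R^3$ are flat
does not extend to rotation invariant energies.

We do not decide whether singular minimizers of \eqref{J} of some other shape
exist in $\R^3$, nor do we determine the first singular dimension for
$G(t)=t^p$.

Let us describe the idea behind the construction. For the degenerate integrand
$\frac12\big((t-1)^+\big)^2$ and $\lambda=\frac32$, the functions
$(|x'|-R^2/|x'|)^+$, $R\ge0$, all have the same renormalized energy in $\R^3$.
Letting $R=\sqrt\ep\,|x_4|$ vary slowly produces a cone in $\R^4$, which solves
the problem for a nearby degenerate integrand. We calibrate it by treating each
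level set of $w/|x'|$ separately. The integrand degenerates only at the gradients
taken on $\{x_4=0\}$. Near that hyperplane we switch the calibration off, paying
for the cutoff with a Hardy type term, and this leaves us free to make the
integrand elliptic.

Choosing the singular function first and the integrand afterwards is a familiar
device, see for instance \cite{MS}. Calibrations depending on the height are used
as in \cite{ABD}, and we only ask for a sign on their divergence, as in
\cite{DPP}. In dimension three we use a different tool: an explicit deformation
that opens a neck at the vertex and preserves $|\nabla u|$ exactly.

The paper is organized as follows. Section 2 contains the definitions and the
calibration inequality. Section 3 treats the degenerate model. In Section 4 we
construct the elliptic integrand and the singular minimizer. Section 5 deals with
dimension three. The Appendix states two classical results that we use.

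\subsection{Assumptions}
We always take $G\in C^1([0,\infty))\cap C^\infty((0,\infty))$ with
\[
G(0)=g(0)=0,\qquad g'>0\ \text{ in }(0,\infty),\qquad g(\infty)=\infty .
\]
We say that $G$ is \emph{of type $p$} if $g(t)/t^{p-1}$ is constant for small $t$
and constant for large $t$. In that case $tg'(t)/g(t)$ lies between two positive
constants, as required in \cite{MW}. For a vector $\sigma$ we put
$G^*(\sigma)=\int_0^{|\sigma|}g^{-1}$. Then
\begin{equation}\label{young}
G(|\xi|)\ge\sigma\cdot\xi-G^*(\sigma),\qquad
\text{with equality if }\sigma=g(|\xi|)\,\xi/|\xi|.
\end{equation}

\subsection{Notation}
\begin{itemize}
\item $N=k+1$ with $k\ge2$; \ $x=(x',z)\in\R^k\times\R$, \ $r=|x'|$, \ $\eta=z/r$.
\item A pair $\sigma=(\sigma^r,\sigma^z)$ stands for the vector
$\sigma^r x'/r+\sigma^z e_N$.
\item $\sigma\wedge B=\sigma^rB^z-\sigma^zB^r$, \ $v^\pm=\max(\pm v,0)$.
\item $\zeta$ is a fixed smooth nonincreasing function with $\zeta=1$ in $[0,1]$
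and $\zeta=0$ in $[2,\infty)$.
\item $a\approx b$ means that $a/b$ lies between two positive constants.
\end{itemize}

\section{Double cones and calibrations}

\begin{defi}
Let $u\ge0$ be locally Lipschitz in $\R^N$. A \emph{competitor} is a function
$w\in W^{1,1}_{\rm loc}(\R^N)$ such that $w-u$ has compact support. We write
$J(w)-J(u)$ for $J_\Omega(w)-J_\Omega(u)$, where $\Omega$ is any bounded open set
containing that support. We call $u$ a \emph{global minimizer} if
$J(w)-J(u)\ge0$ for every competitor.
\end{defi}

\begin{rema}\label{trunc}
Replacing $w$ by $\min\{w^+,\max(u,M)\}$ with $M$ large does not increase the
energy. So we only consider competitors that are nonnegative, locally bounded and
of locally finite energy.
\end{rema}

\begin{defi}
Let $0<\eta_*<\infty$, and let $U\in C^\infty([-\eta_*,\eta_*])$ be even,
positive in the interior and zero at the endpoints. The \emph{double cone} with
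profile $U$ is the function equal to $rU(\eta)$ if $|z|<\eta_*r$, and to zero
otherwise.
\end{defi}

The gradient of a double cone is $\xi=(U-\eta U',U')$. Setting $s=|\xi|$ and
$W=\eta\xi^r-\xi^z$, we have
\begin{equation}\label{xi}
\xi\cdot(1,\eta)=U,\qquad \xi'=U''\,(-\eta,1),\qquad ss'=-U''W .
\end{equation}
A vector field $X=A(\eta)\xi$ is divergence free if and only if
\begin{equation}\label{ode}
(k-1)X^r-\eta(X^r)'+(X^z)'=0,
\end{equation}
or equivalently
\begin{equation}\label{odeA}
A'W=A\big((k-1)\xi^r+(1+\eta^2)U''\big).
\end{equation}
The equation in \ref{P} is \eqref{ode} with $A=g(s)/s$, and the free boundary
condition is $G^*(X(\eta_*))=\lambda$.

\begin{defi}\label{field}
A \emph{field} is a bounded continuous map
$\sigma:\R\times[0,\infty)\to\R^2$, $\sigma=\sigma(\eta,\kappa)$, which is
Lipschitz in $\eta$ with $(1+|\eta|)|\partial_\eta\sigma|$ bounded, and such that
$Q=\int_0^\kappa\sigma\,d\kappa'$ is of class $C^1$. It is \emph{adapted} to a
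double cone if $\sigma(\eta,U(\eta))=g(s)\xi/s$ for $|\eta|<\eta_*$. We set
\[
\T\sigma=k\sigma^r-\eta\,\partial_\eta\sigma^r+\partial_\eta\sigma^z,
\]
\begin{equation}\label{V}
V(\eta,\kappa)=\lambda-G^*(\sigma)+\kappa\sigma^r-\int_0^\kappa\T\sigma\,d\kappa'.
\end{equation}
Finally, we let $V_*(\eta)=V(\eta,U(\eta))$ if $|\eta|<\eta_*$, $V_*(\eta)=0$
otherwise, and $E=V-V_*$.
\end{defi}

Fields give a lower bound for the energy in which no derivative of the
competitor appears.

\begin{lemm}\label{calib}
Let $\sigma$ be a field adapted to the double cone $u$, and let $w$ be a
competitor. Then
\begin{equation}\label{lower}
J(w)-J(u)\ge\int_{\R^N}\Big(E(\eta,w/r)\,\chi_{\{w>0\}}
-V_*(\eta)\,\chi_{\{w=0\}}\Big)\,dx .
\end{equation}
\end{lemm}

\begin{proof}
Let $\kappa=w/r$ and $\Phi_w=r\,Q(\eta,\kappa)$. By the chain rule, in $\{r>0\}$,
\[
\operatorname{div}\Phi_w=\sigma\cdot\nabla w-\kappa\sigma^r
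+\int_0^\kappa\T\sigma\,d\kappa'.
\]
This vanishes a.e.\ in $\{w=0\}$. Hence \eqref{young} gives
\[
G(|\nabla w|)+\lambda\chi_{\{w>0\}}\ge
\operatorname{div}\Phi_w+V(\eta,w/r)\chi_{\{w>0\}},
\]
with equality when $w=u$. The vector field $\Phi_w-\Phi_u$ is bounded and has
compact support. Its divergence is bounded by $C(1+|\nabla w|+1/r)$, which is
locally integrable since $k\ge2$. Testing with $1-\zeta(r/\delta)$ and letting
$\delta\to0$, we see that this divergence has integral zero. Subtracting the
equality for $u$ from the inequality for $w$ gives \eqref{lower}.
\end{proof}

\section{A degenerate model}\label{sec-model}

In this section $k\in\{2,3\}$, $\eta>0$ and $0<\ep<1/16$. We take
\[
U=1-\tau,\qquad \tau=\ep\eta^2,\qquad \eta_*=\ep^{-1/2}>4,
\]
and we use the formulas of Section 2 for all $\eta>0$. Thus
$\xi=(1+\tau,-2\ep\eta)$ and $W=\eta(1+2\ep+\tau)$. Equation \eqref{odeA} reads
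$A'W=A(k-1-2\ep+(k-3)\tau)$, and it is solved by
\begin{equation}\label{A}
A=\tau^q(1+2\ep+\tau)^{\frac{k-3}2-q},\qquad
q=\frac{k-1-2\ep}{2+4\ep}\in(0,1).
\end{equation}
Let $X=A\xi$ and $\rho=|X|=As$. Since $s^2=(1+\tau)^2+4\ep\tau$, we have,
uniformly in $\eta>0$,
\begin{equation}\label{logder}
\frac{\eta s'}s=\frac{2\tau}{1+\tau}\,(1+O(\ep)),\qquad
\frac{\eta\rho'}\rho=k-1+O(\ep).
\end{equation}
So, for small $\ep$, the relation $S(\rho(\eta))=s(\eta)$ defines an increasing
function $S:[0,\infty)\to[1,\infty)$. We put
\[
H(\sigma)=\int_0^{|\sigma|}S,\qquad \lambda_0=H(X(\eta_*)).
\]
The function $H$ is convex, it is smooth except at the origin, and
$\nabla H(X)=\xi$. Moreover,
\begin{equation}\label{hess}
D^2H(\sigma)[B,B]=\frac{S(|\sigma|)}{|\sigma|}\,
\frac{(\sigma\wedge B)^2}{|\sigma|^2}
+S'(|\sigma|)\,\frac{(\sigma\cdot B)^2}{|\sigma|^2}.
\end{equation}
Because $S(0)=1$, $H$ is the conjugate of an integrand that vanishes in $[0,1]$.
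\emph{Throughout this section $V$, $V_*$ and $E$ are computed with $H,\lambda_0$
in place of $G^*,\lambda$.}

For $0\le\kappa<1$ let $y=y(\kappa)\in(0,\eta_*]$ be given by $U(y)=\kappa$. With
$\mu=(k-1)/2$, define
\begin{equation}\label{Sigma}
\begin{gathered}
d=\max\Big\{\mu\Big(1-\frac\eta y\Big),-1\Big\}\in[-1,1],\\
\Sigma(\eta,\kappa)=X(y)+B,\qquad
B=2\ep A(y)\Big(d-\frac58d^2,\ y\,d\Big).
\end{gathered}
\end{equation}
For $\kappa\ge1$ we set $y=0$ and $\Sigma=B=0$. Then $\Sigma$ is bounded and
continuous, and $\Sigma(\eta,U(\eta))=X(\eta)$ for $\eta<\eta_*$.

\begin{lemm}\label{constraint}
If $\ep$ is small enough, then $|\Sigma|\ge\rho(y)/2$ and
\[
H(\Sigma)-\kappa\Sigma^r\le H(X(y))-\kappa X^r(y).
\]
\end{lemm}

\begin{proof}
We may assume $\kappa<1$. In this proof $X,\xi,A,\rho$ are evaluated at $y$, and
constants are absolute. Since $\kappa-\xi^r=-2\ep y^2$ and $\xi^z=-2\ep y$,
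\[
\kappa B^r-\xi\cdot B=\tfrac52\,\ep^2y^2A\,d^2 .
\]
By Taylor's formula it suffices to show that
$D^2H(\sigma)[B,B]\le5\ep^2y^2Ad^2$ for $\sigma$ on the segment from $X$ to
$X+B$.

As $\ep y^2\le1$ and $A\le\rho$, we have $|B|\le C\sqrt\ep\,\rho$. This gives the
first assertion. By \eqref{logder} it also gives $|\sigma|=\rho(\tilde y)$ with
$\tilde y=y(1+O(\sqrt\ep))$, and therefore
\[
\frac{S(|\sigma|)}{|\sigma|}\le\frac{1+C\sqrt\ep}A,\qquad
S'(|\sigma|)\le\frac{C\ep y^2}A .
\]
Next, $\rho\ge A(1+\ep y^2)$ and
\[
\sigma\wedge B=X\wedge B
=2\ep A^2y\Big((1+\ep y^2)d+2\ep\big(d-\tfrac58d^2\big)\Big),
\]
so that $|\sigma\wedge B|\le(1+C\sqrt\ep)\,2\ep Ay|d|\,|\sigma|$. Finally
$|\sigma^z|\le4\ep yA$, whence $|\sigma\cdot B|\le C\ep A|d|\,|\sigma|$. Now
\eqref{hess} yields $D^2H(\sigma)[B,B]\le(4+C\sqrt\ep)\,\ep^2y^2Ad^2$.
\end{proof}

We fix such an $\ep$ for the rest of the construction, and allow constants to
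depend on it. Let $E^\Sigma$ and $V_*^\Sigma$ be the quantities associated with
$\Sigma$, and write
\[
v=\kappa-U(\eta).
\]

\begin{lemm}\label{strict}
We have $E^\Sigma\ge0$ and $V_*^\Sigma\le0$, with $V_*^\Sigma<0$ in $(0,\eta_*)$.
Moreover:
\begin{itemize}
\item[i)] for every compact $K\subset(0,\eta_*)$ there is $c_K>0$ such that
$E^\Sigma\ge c_K\min\{v^2,1\}$ when $\eta\in K$;
\item[ii)] $E^\Sigma\ge c>0$ when $\eta\ge2$ and $y\le1$.
\end{itemize}
\end{lemm}

\begin{proof}
Let $\Gamma(\kappa)=H(X(y))-\kappa X^r(y)$. This function is continuous,
$\Gamma(0)=\lambda_0$, and $\Gamma=0$ for $\kappa\ge1$. For $\kappa<1$ we use
$d\kappa=U'(y)\,dy$, $\nabla H(X)-(\kappa,0)=U'(y)(-y,1)$ and \eqref{ode} to get
\[
\Gamma'(\kappa)=-y(X^r)'+(X^z)'-X^r=-kX^r(y).
\]
On the other hand, $\T\Sigma=kX^r(y)+e$ with $e=\T B$. Hence, by Lemma
\ref{constraint},
\[
V(\eta,\kappa)=\Gamma(\kappa)-\big(H(\Sigma)-\kappa\Sigma^r\big)
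-\int_0^\kappa e\,d\kappa'\ge-\int_0^\kappa e\,d\kappa',
\]
with equality if $\kappa=U(\eta)$. Thus
\begin{equation}\label{int-e}
E^\Sigma\ge\int_\kappa^{U^+(\eta)}e\,d\kappa',\qquad
V_*^\Sigma=-\int_0^{U^+(\eta)}e\,d\kappa'.
\end{equation}
Where $d>-1$ we have $y\,\partial_\eta d=-\mu$ and
$-\eta\,\partial_\eta d=\mu-d$, so
\begin{align*}
\frac e{2\ep A(y)}
&=k\Big(d-\frac58d^2\Big)+\Big(1-\frac54d\Big)(\mu-d)-\mu\\
&=\frac d8\,\big(3(k-1)-5(k-2)d\big).
\end{align*}
The last factor is at least $1$, both for $k=2$ and for $k=3$. In the interior of
$\{d=-1\}$ the same quotient equals $-13k/8$. So, for $\kappa<1$, the function
$e$ has the sign of $d$, which is the sign of $U(\eta)-\kappa$, and
$|e|\ge\ep A(y)|d|/4$. For $\kappa\ge1$ it vanishes. The signs of $E^\Sigma$ and
$V_*^\Sigma$ now follow from \eqref{int-e}.

For i), note that $|d|\approx|v|$ when $\eta\in K$ and $|v|$ is small, and that
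the first integral in \eqref{int-e} grows as $\kappa$ moves away from $U(\eta)$.
In case ii), the interval of integration contains $[U(3/2),U(1)]$, on which
$|d|\ge\mu/3$.
\end{proof}

We want to replace $\Sigma$ by $X(\eta)$ for small $\eta$. For $0<\eta\le2$ let
\[
Y=\Sigma-X(\eta),\qquad
D(P)=H(X(\eta)+P)-H(X(\eta))-\xi(\eta)\cdot P .
\]
The function $D$ is convex and nonnegative, and $D(0)=0$. Let also
\[
\psi=v\,\frac{(\tau+v^-)^q}{\tau+|v|},\qquad
\Psi=\int_{U(\eta)}^\kappa\psi\,d\kappa'.
\]
We have $\tau+v^-=\ep\max\{\eta,y\}^2\le1$, so $|\psi|\le1$. On each side of
$v=0$ the quotient $\psi/v$ decreases with $|v|$. Therefore
\begin{equation}\label{hardy}
0\le v\psi\le2\Psi .
\end{equation}
The two dimensions now have to be distinguished. We define
\[
\mathcal R=
\begin{cases}
\{0<\eta\le2,\ \kappa\ge0\}&\text{if }k=3,\\
\{0<\eta\le2,\ \kappa\ge0,\ y(\kappa)\le2\eta\}&\text{if }k=2.
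\end{cases}
\]
If $(\eta,\kappa)\in\mathcal R$, the segment joining it to $(\eta,U(\eta))$ lies
in $\mathcal R$.

\begin{lemm}\label{equator}
There are constants $C_1,c_1>0$ such that, with $Z=-c_1\psi\,(1,\eta)$, the
following hold in $\mathcal R$:
\begin{equation}\label{YZ}
|Y^r|+\frac{|Y^z|}\eta\le C_1|\psi|,\qquad
Z^r\ge-\frac12X^r(\eta),\qquad D(Z)\le\frac{c_1}2\,\Psi .
\end{equation}
\end{lemm}

\begin{proof}
By \eqref{A}, the functions $A(y)/y^{2q}$, $X^r(y)/y^{2q}$ and
$-X^z(y)/y^{2q+1}$ are smooth and positive in $[0,\eta_*]$. There are three
cases in the first estimate.

If $\eta/2\le y\le2\eta$, then $v=\ep(\eta^2-y^2)$ and
$|\psi|\approx\eta^{2q-1}|y-\eta|$. Since $|d|\le C|y-\eta|/\eta$, the estimate
follows from the mean value theorem.

If $y<\eta/2$, then $v\ge3\tau/4$ and $\psi\approx\eta^{2q}$, while
$|Y^r|+|Y^z|/\eta\le C\eta^{2q}$.

If $y>2\eta$, then $|\psi|\approx y^{2q}$ and $|Y^r|\le Cy^{2q}$. In this case
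$k=3$ and $\mu=1$, so that $\Sigma^z=-2\ep A(y)\,\eta$. Hence
$|Y^z|\le C\eta\,y^{2q}$.

The second estimate holds for small $c_1$ because
$\psi\le\tau^q\le CX^r(\eta)$. It implies that, for $\sigma$ on the segment from
$X(\eta)$ to $X(\eta)+Z$,
\[
c\,\tau^q\le|\sigma|\le C(\tau+v^-)^q,\qquad
|\sigma\wedge(1,\eta)|=AW\le C\tau^{q+\frac12}\le C|\sigma|^{1+\frac1{2q}},
\]
with constants independent of $c_1$. By \eqref{A} and \eqref{logder},
$S'(t)\le Ct^{1/q-1}$ for bounded $t$. So \eqref{hess} gives
$D^2H(\sigma)[Z,Z]\le Cc_1^2\psi^2|\sigma|^{1/q-1}$. Using $q<1$ and
\eqref{hardy}, we obtain
\[
D(Z)\le Cc_1^2\,\psi^2(\tau+v^-)^{1-q}\le Cc_1^2\,v\psi\le2Cc_1^2\,\Psi .
\]
The third estimate follows by taking $c_1$ small.
\end{proof}

We can now perform the cutoff.

\begin{prop}\label{glued}
There exist $\eta_0\in(0,1/2)$, $\theta>0$ and a bounded map
$\sigma:(0,\infty)\times[0,\infty)\to\R^2$ with the following properties.
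\begin{itemize}
\item[a)] $\sigma=X(\eta)$ if $\eta\le\eta_0$ or if $\kappa=U(\eta)$. In each set
$\{\eta\ge\delta\}$, $\delta>0$, the map $\sigma$ has the regularity required in
Definition \ref{field}.
\item[b)] $E\ge0$ in $\mathcal R\cup\{\eta\ge2\}$. At the points of this set
where $\eta\ge\eta_0$ and $|\sigma|\le\theta$, we have $E\ge\theta$.
\item[c)] $V_*\le0$ for $\eta\ge2$. If $k=3$, then also
\begin{equation}\label{balance}
\int_0^2V_*^+\,d\eta+\int_2^3V_*\,d\eta<0 .
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
Let $\gamma=c_1/(2C_1)$ and
\[
\omega(\eta)=\zeta(\eta)\exp\Big(-\gamma\int_0^\eta
\big(1-\zeta(t/\eta_0)\big)\frac{dt}t\Big),\qquad
\bar\omega=-\frac{\eta\,\omega'}\gamma\ge0 .
\]
Then $\omega=1$ in $(0,\eta_0]$, $\omega=0$ in $[2,\infty)$, and
$\bar\omega\le\omega\le1$ in $(0,1]$. As $\eta_0\to0$, we have
$\int_0^2\omega\to0$, and $\omega+\bar\omega\to0$ uniformly in $[1,2]$. We take
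$\sigma=\Sigma$ for $\eta\ge2$, and
\[
\sigma=X(\eta)+P,\qquad P=(1-\omega)Y+\bar\omega Z,\qquad\text{for }\eta\le2 .
\]
In $\{\eta\ge\delta\}$ the derivative $\partial_\eta\sigma$ is bounded, and it
vanishes for $\eta>3\eta_*$. It is continuous off the curves $v=0$ and
$\eta=(1+1/\mu)y$, each of which meets a line $\eta=\text{const}$ at most once.
This gives a).

\smallskip
\emph{Step 1. A lower bound for $E$.} By \eqref{ode},
$\T(X(\eta))=X^r(\eta)$. So, for $\eta\le2$, formula \eqref{V} gives
\begin{equation}\label{EL}
E=L[P]-D(P),\qquad V_*=\lambda_0-H(X)-\int_0^U\T P\,d\kappa',
\end{equation}
where $X,\xi,U$ are evaluated at $\eta$ and
\[
L[P]=\kappa P^r-\xi\cdot P-\int_U^\kappa\T P\,d\kappa'.
\]
The same formulas with $Y$ in place of $P$ give $E^\Sigma$ and $V_*^\Sigma$. For
any scalar function $f$ we have $\T(f\,(1,\eta))=(k+1)f$. Hence
\[
\T P=(1-\omega)\T Y-f_0,\qquad
f_0=(k+1)c_1\bar\omega\psi+\omega'(Y^z-\eta Y^r).
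\]
By \eqref{YZ} and the choice of $\gamma$, the last term is at most
$\frac12c_1\bar\omega|\psi|$ in absolute value in $\mathcal R$. Thus, in
$\mathcal R$,
\begin{equation}\label{f0}
f_0\,\psi\ge0,\qquad |f_0|\ge\tfrac52c_1\bar\omega|\psi| .
\end{equation}
Moreover $\kappa Z^r-\xi\cdot Z=-c_1v\psi\ge-2c_1\Psi$, by \eqref{xi} and
\eqref{hardy}. It follows that
$L[P]\ge(1-\omega)L[Y]+\frac12c_1\bar\omega\Psi$. Using \eqref{YZ} once more,
\begin{equation}\label{key}
E\ge(1-\omega)E^\Sigma
+\Big[(1-\omega)D(Y)+\bar\omega D(Z)-D(P)\Big]\qquad\text{in }\mathcal R .
\end{equation}

For $\eta\le1$ the bracket is nonnegative by convexity, since
$\bar\omega\le\omega$ and $D(0)=0$. Let $1\le\eta\le2$. Then
$|Y|+|Z|\le C\min\{|v|,1\}$. Also, $H$ is locally Lipschitz, and it is smooth in
a ball of fixed radius around $X(\eta)$. Therefore
$|D(P_1)-D(P_2)|\le C(|P_1|+|P_2|)|P_1-P_2|$ on bounded sets, and the bracket is
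at least $-C(\omega+\bar\omega)\min\{v^2,1\}$, with $C$ independent of $\eta_0$.
By Lemma \ref{strict} i), if $\eta_0$ is small,
\begin{equation}\label{half}
E\ge\tfrac12(1-\omega)E^\Sigma\ge0\qquad\text{in }\mathcal R .
\end{equation}

\smallskip
\emph{Step 2. Proof of c).} For $\eta\ge2$ we have $V_*=V_*^\Sigma\le0$, and
$\int_2^3V_*$ is negative and independent of $\eta_0$. Let $k=3$ and $\eta\le2$.
By \eqref{f0}, $f_0\le0$ for $\kappa<U$. So \eqref{EL} gives
\[
V_*\le(1-\omega)V_*^\Sigma+\omega\big(\lambda_0-H(X)\big)\le\lambda_0\,\omega .
\]
Hence \eqref{balance} holds for small $\eta_0$. We fix $\eta_0$ so that
\eqref{balance} and \eqref{half} hold and $\bar\omega\le1$.

\smallskip
\emph{Step 3. Proof of b).} The inequality $E\ge0$ follows from \eqref{half} and
Lemma \ref{strict}. Let $\eta\ge2$ and $|\sigma|\le\rho(1)/2$. Then $y\le1$ by
Lemma \ref{constraint}, and $E\ge c$ by Lemma \ref{strict} ii).

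Now take a point of $\mathcal R$ with $\eta\ge\eta_0$, and let
$a=\min_{[\eta_0,2]}X^r>0$. By \eqref{YZ},
$\sigma^r\ge a/2-(1-\omega)|Y^r|$. If $|\sigma|\le a/4$, it follows that
$(1-\omega)\min\{|v|,1\}\ge c$. Then \eqref{half} and Lemma \ref{strict} i)
bound $E$ from below by a positive constant. This proves b) for $\theta$ small.
\end{proof}

\section{The singular minimizer}

We keep the notation of Section \ref{sec-model}. We first modify the cone in a
thin sector, making it harmonic near $\{z=0\}$.

\begin{lemm}\label{regular}
For every small $\delta>0$ there are smooth even functions $\tilde U$ and
$\tilde A>0$ on $\R$ that satisfy \eqref{odeA} and agree with $U$ and $A$ for
$\eta\ge\delta$. In $[0,\delta]$ we have $\tilde U>0$, $\tilde U''<0$ and
$\tilde A'\ge0$, and $\tilde A$ is constant near $0$. The modulus $\tilde s$ of
the corresponding gradient $\tilde\xi$ satisfies $\tilde s(0)>0$ and
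$\tilde s'>0$ for $\eta>0$.
\end{lemm}

\begin{proof}
In $[0,1]$ the profile $U$ solves the linear equation
\begin{equation}\label{b}
(1+\eta^2)U''=-(k-1)\,b(\eta)\,(U-\eta U')
\end{equation}
with $b=b_0:=\frac{2\ep(1+\eta^2)}{(k-1)(1+\tau)}\in(0,1)$. Consider the convex
set of smooth functions $b:[0,\delta]\to(0,1]$ such that $b=1$ near $0$ and
$b=b_0$ near $\delta$. For each of them let $\tilde U$ solve \eqref{b} with the
Cauchy data of $U$ at $\delta$. Then
$(\tilde\xi^r)'=(k-1)b\,\eta\,\tilde\xi^r/(1+\eta^2)$. So
$\tilde\xi^r=1+O(\delta^2)$, $\tilde U''<0$, and
\[
\tilde U'(0)=-2\ep\delta+(k-1)\big(1+O(\delta^2)\big)\int_0^\delta b\,d\eta .
\]
The mean value of $b$ can be made arbitrarily close to $0$ or to $1$, so
$\tilde U'(0)$ takes both signs. By continuity along a segment of functions $b$,
there is one for which $\tilde U'(0)=0$.

Since $b=1$ near $0$, uniqueness for \eqref{b} shows that the even extension of
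$\tilde U$ is smooth. In $(0,\delta]$ we have $\tilde U'<0$. Hence $\tilde U>0$,
$\tilde W>0$ and, by \eqref{xi}, $\tilde s'>0$. Finally, \eqref{odeA} becomes
$\tilde A'/\tilde A=(k-1)(1-b)\tilde\xi^r/\tilde W$, and we solve it with
$\tilde A(\delta)=A(\delta)$.
\end{proof}

We now define the integrand. Let $\sigma,\eta_0,\theta$ be given by Proposition
\ref{glued}, and take $\delta<\eta_0$ with $2\rho(\delta)\le\theta$. Let
$\tilde X=\tilde A\tilde\xi$, and choose $\bar\eta>\eta_*$ with
$\rho(\bar\eta)\ge\sup|\sigma|$. Set
\begin{equation}\label{defg}
g(\tilde s(\eta))=\tilde A(\eta)\,\tilde s(\eta),\qquad 0\le\eta\le\bar\eta .
\end{equation}
The function $g$ is linear near $\tilde s(0)$. By Lemma \ref{regular} and
\eqref{logder}, it is smooth and positive in $[\tilde s(0),s(\bar\eta)]$, with
$g'>0$. Given $1<p<\infty$, we extend it to $[0,\infty)$ so that $G=\int_0^tg$
satisfies our assumptions and is of type $p$. We put
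\begin{equation}\label{defu}
\lambda=G^*(X(\eta_*))>0,\qquad u=r\,\tilde U(\eta)^+ .
\end{equation}
Then $u$ is a double cone, and it solves \ref{P} classically except at the
origin.

Our main result is

\begin{theo}\label{main}
Let $1<p<\infty$, and let $\ep>0$ be small enough. There exist an integrand $G$
of type $p$, a constant $\lambda>0$ and a one-homogeneous global minimizer $u$ of
\eqref{J} in $\R^4$ with
\[
\partial\{u>0\}=\{x_1^2+x_2^2+x_3^2=\ep\,x_4^2\}.
\]
If $p=2$, one can take $G(t)=F(t^2)$ with $F\in C^\infty([0,\infty))$ convex,
$F'>0$, and $F''$ compactly supported in $(0,\infty)$.
\end{theo}

\begin{proof}
We use the construction above with $k=3$. Step 1 is also valid for $k=2$.

\smallskip
\emph{Step 1. A field for $G$.} Let $\tilde\sigma=\tilde X(\eta)$ for
$0\le\eta\le\eta_0$ and $\tilde\sigma=\sigma$ for $\eta\ge\delta$. The two
definitions agree where they overlap. Extend $\tilde\sigma^r$ evenly and
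$\tilde\sigma^z$ oddly in $\eta$. This is a field adapted to $u$. Let
$\tilde V,\tilde V_*,\tilde E$ be computed from it with the true $G^*$ and
$\lambda$. They are even in $\eta$.

We have $g^{-1}=S$ in $[\rho(\delta),\rho(\bar\eta)]$, while in
$[0,\rho(\delta)]$ both functions take values in $[0,2]$. So, on the range of
$\sigma$, the difference $(G^*-\lambda)-(H-\lambda_0)$ vanishes if
$|\sigma|\ge\rho(\delta)$, and it is at most $2\rho(\delta)\le\theta$ in absolute
value otherwise.

For $\eta\ge\delta$ it follows that $\tilde V_*=V_*$, that
$\tilde E\ge E-\theta$, and that $\tilde E=E$ where $|\sigma|>\theta$. For
$\eta\le\eta_0$, \eqref{ode} gives $\tilde V=\lambda-G^*(\tilde X)$. So there
$\tilde E=0$ and $\tilde V_*\le\lambda\le\lambda_0+\theta$. Proposition
\ref{glued} now yields
\begin{equation}\label{final}
\tilde E\ge0\ \text{ in }\{0\le\eta\le\eta_0\}\cup\mathcal R\cup\{\eta\ge2\},
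\qquad \tilde V_*\le0\ \text{ for }\eta\ge2 .
\end{equation}

\smallskip
\emph{Step 2. Minimality.} Since $k=3$, \eqref{final} says that $\tilde E\ge0$
everywhere. We take $\delta$ so small that \eqref{balance} also holds for
$\tilde V_*$. This is possible because the left hand side increases by at most
$(\lambda_0+\theta)\delta$.

Let $w$ be a competitor. On each line parallel to $e_4$, the function $u$ is even
in $z$, nonincreasing in $|z|$, and zero for $|z|\ge\eta_*r$. So the Steiner
symmetrization of $w$ in the variable $z$ is again a competitor, and by Theorem
\ref{steiner} its energy is not larger. We may thus assume that $w$ is even in
$z$ and nonincreasing in $|z|$.

Fix $x'\ne0$, and integrate the integrand of \eqref{lower} over $z>0$. If $w>0$
for $0<\eta<2$, the integrand is nonnegative, by \eqref{final}. Otherwise $w=0$
for all $\eta\ge2$, and the integral is at least
\[
r\Big(-\int_0^2\tilde V_*^+\,d\eta-\int_2^3\tilde V_*\,d\eta\Big)>0 .
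\]
Lemma \ref{calib} gives $J(w)-J(u)\ge0$.

\smallskip
\emph{Step 3. The case $p=2$.} For $k=3$ the function $A$ in \eqref{A} is
increasing. Hence, by Lemma \ref{regular} and \eqref{defg}, $g(t)/t$ is
nondecreasing in $[\tilde s(0),s(\bar\eta)]$ and constant near $\tilde s(0)$. We
extend it by a constant to the left, and to the right as a smooth nondecreasing
function that is eventually constant. Since $2F'(t^2)=g(t)/t$, the last assertion
follows.
\end{proof}

Adding variables we obtain

\begin{coro}\label{cyl}
Let $G$ and $\lambda$ be as in Theorem \ref{main}. For every $N\ge4$ there is a
global minimizer of \eqref{J} in $\R^N$ whose free boundary is singular exactly
along a linear subspace of dimension $N-4$.
\end{coro}

\begin{proof}
Extend $u$ to $\R^4\times\R^{N-4}$ as a function of the first four variables.
Since $G$ is increasing, discarding the last $N-4$ derivatives of a competitor
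does not increase its energy. Now apply Theorem \ref{main} on almost every four
dimensional slice.
\end{proof}

With $k=2$, the same construction gives

\begin{theo}\label{stable}
Let $1<p<\infty$. There exist an integrand $G$ of type $p$, constants
$\lambda,c>0$, and a double cone $u$ in $\R^3$ solving \ref{P} away from the
origin, such that $J(w)-J(u)\ge0$ for every competitor with $w\ge u-c|x|$. In
particular, $u$ is stable under domain variations compactly supported in
$\R^3\setminus\{0\}$.
\end{theo}

\begin{proof}
Take $c=\ep\eta_0^2$. The truncation in Remark \ref{trunc} preserves the
condition on $w$. For $|\eta|\le2$ we have $|x|\le3r$, so
$w/r\ge\tilde U(\eta)-3\ep\eta_0^2>0$. If in addition $|\eta|\ge\eta_0$, then
$w/r\ge U(2\eta)$, that is, $(|\eta|,w/r)\in\mathcal R$. By \eqref{final}, the
integrand in \eqref{lower} is nonnegative.
\end{proof}

\section{Double cones in dimension three}

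We now return to an arbitrary integrand, and show that the restriction on the
competitors in Theorem \ref{stable} can never be removed.

\begin{theo}\label{three}
Let $G$ satisfy the assumptions of Section 1 and let $\lambda>0$. No double cone
in $\R^3$ is a global minimizer of \eqref{J}.
\end{theo}

\begin{proof}
Suppose that the double cone $u$, with profile $U$, is a global minimizer. Outer
and domain variations show that it solves \ref{P} away from the origin. Then $s>0$
in $[-\eta_*,\eta_*]$, by \eqref{xi} and the free boundary condition. Let
$A=g(s)/s$ and $X=A\xi$.

\smallskip
\emph{Step 1. The profile.} The Hessian of $\xi\mapsto G(|\xi|)$ is positive
definite. So \eqref{xi} and \eqref{ode} give $U''=-b\,\xi^r$ with $b$ smooth and
positive. Since $(\xi^r)'=\eta\,b\,\xi^r$ and $\xi^r(0)=U(0)>0$, we get
$\xi^r>0$ and $U''<0$. Hence $W/\eta$ is smooth, even and positive. Define
\[
\beta=-\frac{\xi^z}W,\qquad m=\frac sW .
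\]
The functions $\beta$ and $\eta m$ are smooth and even, with $0<\beta<1$ and
$\eta m>0$. They satisfy
\begin{equation}\label{beta}
1-\beta=\frac{\eta\,\xi^r}W,\qquad \eta^2m^2=\eta^2\beta^2+(1-\beta)^2 .
\end{equation}
Using $W'=\xi^r-(1+\eta^2)U''$ and $W^2+U^2=(1+\eta^2)s^2$, we find
\[
W^2m'=\frac{U''U^2}s-s\,\xi^r<0\qquad\text{in }(0,\eta_*].
\]

\smallskip
\emph{Step 2. Opening a neck.} By Step 1, the hyperboloids
\begin{equation}\label{hyp}
r^2=\frac{z^2}{y^2}+m(y)^2,\qquad 0<y\le\eta_*,
\end{equation}
smoothly foliate the region $\{r^2\ge z^2/\eta_*^2+m(\eta_*)^2\}$. In that region
let $y=y(x)$ be the parameter of the leaf through $x$, and put
\[
\bar u=\varrho\,U(y),\qquad \varrho=\sqrt{r^2-\beta(y)^2}.
\]
Elsewhere let $\bar u=0$. By \eqref{beta} and \eqref{hyp},
$(\varrho y)^2=z^2+(1-\beta)^2>0$. With $\xi$ and $\beta$ evaluated at $y$, we
compute
\[
d\bar u=\xi^r\,d\varrho+\xi^z\,d(\varrho y)
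=\frac{\xi^r}\varrho\,(r\,dr-\beta\,d\beta)
+\frac{\xi^z}{\varrho y}\,\big(z\,dz-(1-\beta)\,d\beta\big).
\]
The terms in $d\beta$ cancel, because $\xi^r\beta=-\xi^z(1-\beta)/y$. For the
same reason,
\begin{equation}\label{same}
|\nabla\bar u|^2=(\xi^r)^2\Big(1+\frac{\beta^2}{\varrho^2}\Big)
+(\xi^z)^2\Big(1-\frac{(1-\beta)^2}{\varrho^2y^2}\Big)=s(y)^2 .
\end{equation}
In particular $\bar u$ is Lipschitz.

\smallskip
\emph{Step 3. The energy in a cylinder.} Let $\mathcal C_R=\{r<R\}$. The part of
$\mathcal C_R$ covered by the leaves with parameter less than $y$ has volume
$\frac{4\pi}3y\,\big((R^2-m(y)^2)^+\big)^{3/2}$. The set
$\mathcal C_R\cap\{|\eta|<y\}$ has volume $\frac{4\pi}3yR^3$. The difference of
these volumes is
\[
\nu_R(y)=-2\pi R\,y\,m^2+\frac{4\pi}3R^3y\,\varphi\Big(\frac mR\Big),\qquad
\varphi(t)=\big((1-t^2)^+\big)^{3/2}-1+\frac32t^2 .
\]
Note that $0\le\varphi(t)\le C\min\{t^2,t^4\}$, and that $\varphi\ge1/2$ in
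$[1,\infty)$. Let $f(y)=G(s(y))+\lambda$. By \eqref{same} and an integration by
parts,
\[
J_{\mathcal C_R}(\bar u)-J_{\mathcal C_R}(u)
=f(\eta_*)\,\nu_R(\eta_*)-\int_0^{\eta_*}f'\,\nu_R\,dy .
\]
Now $m\approx1/y$ and, by \eqref{xi}, $f'=-AU''W\approx y$. Hence there is a
constant $a$ such that, for large $R$,
\begin{equation}\label{gain}
J_{\mathcal C_R}(\bar u)-J_{\mathcal C_R}(u)=aR-I_R+O(1/R),
\end{equation}
where
\[
I_R=\frac{4\pi}3R^3\int_0^{\eta_*}f'\,y\,\varphi\Big(\frac mR\Big)\,dy\approx1 .
\]
Indeed, the lower bound for $I_R$ comes from the interval $0<y<c/R$, where
$m\ge R$. The upper bound comes from $\varphi\le C\min\{t^2,t^4\}$.

\smallskip
\emph{Step 4. Gluing to the cone.} By Theorem \ref{whitney}, $U$, $\beta$ and
$y^2m^2$ are smooth functions of $y^2$. Equation \eqref{hyp} reads
$y^2=\eta^2+r^{-2}y^2m(y)^2$, and for large $r$ we solve it for $y^2$ by the
implicit function theorem. Thus, for large $r$,
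\[
\bar u=r\,\mathcal U(\eta,r^{-2})\quad\text{if }|\eta|<\eta_*(r^{-2}),
\qquad \bar u=0\quad\text{otherwise.}
\]
Here $\mathcal U(\eta,h)$ and $\eta_*(h)$ are smooth for $h$ near $0$,
$\mathcal U$ is even in $\eta$, $\mathcal U(\eta,0)=U(\eta)$, $\eta_*(0)=\eta_*$
and $\mathcal U(\eta_*(h),h)=0$.

Let $h(r)=\zeta(r/R)\,r^{-2}$. Define $w_R=\bar u$ in $\mathcal C_R$, and outside
$\mathcal C_R$ use the last display with $h(r)$ in place of $r^{-2}$. Then
$w_R=u$ for $r\ge2R$, and $w_R$ is a competitor.

Let $j(r)$ be the difference between the energy densities of $w_R$ and $u$,
integrated over $\{|x'|=r\}$. For large $r$, $j(r)/r^2$ is a fixed smooth
function of $(h,rh')$, and $|h|+|rh'|\le Cr^{-2}$. Put
$\phi=r\,h(r)\,\partial_h\mathcal U(\eta,0)$, and denote values at $\eta=\eta_*$
by a star. Taylor's formula gives, uniformly in $R$,
\[
j(r)=2\pi r\Big(\int_{-\eta_*r}^{\eta_*r}X\cdot\nabla\phi\,dz
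+\frac{2f_*\,\phi_*}{|\xi^z_*|}\Big)+O(r^{-2}).
\]
Since $U(\eta_*)=0$, we have $s_*^2=W_*|\xi_*^z|$. So the free boundary condition
$f_*=A_*s_*^2$ can be written as $f_*/|\xi^z_*|=\eta_*X^r_*-X^z_*$. Together with
$\operatorname{div}X=0$, this gives
\[
j(r)=\frac d{dr}\Big(2\pi r\int_{-\eta_*r}^{\eta_*r}X^r\phi\,dz\Big)+O(r^{-2})
=a'\,\frac d{dr}\big(r^3h\big)+O(r^{-2}),
\]
where $a'=2\pi\int_{-\eta_*}^{\eta_*}X^r\,\partial_h\mathcal U(\eta,0)\,d\eta$.

Integrating from a fixed large radius to $R$ and comparing with \eqref{gain}, we
get $a'=a$. Integrating from $R$ to $2R$, we get
$\int_R^{2R}j\,dr=-aR+O(1/R)$. Adding this to \eqref{gain},
\[
J(w_R)-J(u)=-I_R+O(1/R).
\]
This is negative for large $R$, a contradiction.
\end{proof}

\appendix
\section{}

We record the two outside results used in the proofs. The first is the
P\'olya--Szeg\H o inequality for Steiner symmetrization; see \cite{CF}.

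\begin{theo}\label{steiner}
Let $B\subset\R^k$ be a ball, and let $w\in W^{1,1}(B\times\R)$ be nonnegative
and vanish for large $|z|$. Let $w^*(x',\cdot)$ be the symmetric decreasing
rearrangement of $w(x',\cdot)$. Then $w^*\in W^{1,1}_{\rm loc}(B\times\R)$,
$|\{w^*>0\}|=|\{w>0\}|$, and
\[
\int_{B\times\R}G(|\nabla w^*|)\,dx\le\int_{B\times\R}G(|\nabla w|)\,dx
\]
for every convex $G:[0,\infty)\to[0,\infty)$ with $G(0)=0$.
\end{theo}

The second is due to Whitney \cite{Wh}.

\begin{theo}\label{whitney}
If $f\in C^\infty([-a,a])$ is even, there is $\hat f\in C^\infty(\R)$ with
$f(y)=\hat f(y^2)$.
\end{theo}

\end{document}
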